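\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\tor}{\operatorname{Tor}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\topd}{\operatorname{end}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\ann}{\operatorname{Ann}}

\begin{document}
\title[Regularity of tensor products in arbitrary dimension]
{The regularity of tensor products when $\tor_1$ has arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the Castelnuovo-Mumford regularity of $M\otimes N$ with no
restriction on $\tor_1^R(M,N)$. If this module has dimension at most
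$\delta\geq1$, then $\reg(M\otimes N)<r+(12\mu)^{F_{\delta-1}}$, where
$r=\reg(M)+\reg(N)$, $\mu\geq 1$ bounds $\dim_K(M\otimes N)_r$, and $F_j$ is
the $j$th Fibonacci number. For $\delta=1$ this is a theorem of Caviglia. The
exponent is optimal for $\delta\leq5$, and in general it cannot be smaller
than $3^{(\delta-3)/3}$. The proof also shows that an ideal generated in
degrees at most $d$ in $n\geq2$ variables has regularity at most
$(12d)^{F_{n-1}}$, so the base $2$ in the classical doubly exponential bound
can be replaced by the golden ratio.
\end{abstract}
\subjclass{Primary 13D02, 13D45}
\keywords{Castelnuovo-Mumford regularity, tensor product, hyperplane section}
\maketitle

\section{Introduction}
Let $M$ and $N$ be finitely generated graded modules over the standard graded
polynomial ring $R=K[x_1,\dots,x_n]$, where $K$ is a field. Extending work of
Conca and Herzog \cite{CH} and of Sidman \cite{S}, Caviglia \cite{Ca} proved
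that $\reg(M\otimes N)\leq\reg(M)+\reg(N)$ whenever
$\dim\tor_1^R(M,N)\leq1$. Under the same assumption Eisenbud, Huneke and
Ulrich \cite{EHU} bounded the regularity of all the modules $\tor_i^R(M,N)$,
and Chardin \cite{Ch} obtained versions for several modules and for singular
rings. The inequality is false as soon as $\tor_1^R(M,N)$ is allowed to have
dimension two. For arbitrary $M$ and $N$ one can fall back on the bounds of
Chardin, Fall and Nagel \cite{CFN} in terms of a presentation. These involve
the exponent $2^{\dim(M\otimes N)-2}$, and they do not take into account how
small $\tor_1^R(M,N)$ is.

In Section 3 we remove the assumption on the dimension. Let $F_0=0$,
$F_1=1$, $F_2=1,\dots$ be the Fibonacci numbers, let $r=\reg(M)+\reg(N)$, and
let $\mu\geq1$ be an upper bound for $\dim_K(M\otimes N)_r$. We prove that,
for every $\delta\geq1$,
\begin{equation}\label{main}
\dim\tor_1^R(M,N)\leq\delta\quad\Longrightarrow\quad
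\reg(M\otimes N)\leq\reg(M)+\reg(N)+(12\mu)^{F_{\delta-1}}-1.
\end{equation}
The bound involves neither $n$ nor $\dim(M\otimes N)$, and for $\delta=1$ it
is Caviglia's inequality. We deduce it from a bound for modules over a
polynomial ring in $\delta$ variables.

That bound is proved in Section 4, and it is new already for cyclic modules.
If $n\geq2$ and $I\subset R$ is generated by forms of degree at most $d$, it
gives
\[
\reg(I)\leq(12d)^{F_{n-1}}.
\]
The classical bound of Galligo and Giusti, proved in all characteristics by
Caviglia and Sbarra \cite{CS}, is $(2d)^{2^{n-2}}$. It was refined to
$(3d^3)^{2^{n-4}}$, for $n\geq4$, in \cite[Example 3.6]{CFN}; see also
\cite{CD}. For the related problem of bounding the degrees of syzygies,
Lazard \cite{La} obtained an exponent growing like $(\sqrt3)^n$. Ours grows
like $((1+\sqrt5)/2)^n$. In four and five variables it gives the orders $d^2$
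and $d^3$, which are attained by examples of Chardin and Fall \cite{CF}. We
also show that the largest regularity of an ideal with $\dim R/I=2$ has order
$d^{n-2}$. The results of \cite{CF} place it between $d^{n-2}$ and $d^{n-1}$.

In Section 5 we show that the exponent of $\mu$ in \eqref{main} cannot be
smaller than $\gamma_{\delta-2}$, where $\gamma_k$ is the largest product of
positive integers with sum $k$, and $\gamma_0=1$. The first values are
\[
\begin{array}{c|ccccccc}
\delta&2&3&4&5&6&7&8\\ \hline
F_{\delta-1}&1&1&2&3&5&8&13\\
\gamma_{\delta-2}&1&1&2&3&4&6&9
\end{array}
\]
Thus \eqref{main} is optimal up to a constant factor in the correction term
for $\delta\leq5$. For $\delta\geq6$ we do not determine the optimal exponent.
One has $\gamma_k\geq3^{(k-1)/3}$, and the same construction gives ideals in
$n$ variables whose regularity has order at least $d^{\gamma_{n-4}}$ as
$d\to\infty$. In Yap's refinement \cite{Y} of the examples of Mayr and Meyer
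\cite{MM}, the exponent of $d$ grows only like $2^{n/2}$.

\section{Generalities}
Unless we say otherwise, modules are finitely generated and graded. A module
is \emph{linearly presented} if it is the cokernel of a map
$R(-1)^b\to R^a$. Extending $K$ changes no regularity, dimension or Hilbert
function, so in Sections 2--4 we take $K$ algebraically closed.

Let $V$ be a module of finite length $\ell(V)$, and write $\topd V$ for the
largest degree in which $V$ is nonzero (with $\topd 0=-\infty$). For a form
$f$ we have $\ell(V/fV)=\ell(0:_Vf)$. Hence, for a submodule $V'\subseteq V$
and forms $f,f'$,
\begin{equation}\label{sub}
\ell(V'/fV')\leq\ell(V/fV),\qquad
\ell(V/ff'V)\leq\ell(V/fV)+\ell(V/f'V).
\end{equation}
If $x$ is a linear form, then $\dim V_t\leq\dim V_{t-1}+\dim(V/xV)_t$, and
therefore
\begin{equation}\label{width}
\dim V_t\leq\ell(V/xV)\quad\text{for all }t.
\end{equation}

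A linear form $x$ is \emph{filter regular} on $P$ if it is a nonzerodivisor
on $P/H^0_{R_+}(P)$. General linear forms have this property, and for such an
$x$ we have, by \cite[Proposition 1.2]{CH},
\begin{equation}\label{section}
\reg(P)=\max\{\topd H^0_{R_+}(P),\ \reg(P/xP)\}.
\end{equation}

We use the following case of \cite[Lemma 3.1]{Ca}; see also
\cite[Lemma 2.2]{CFN}.

\begin{lemma}\label{complex}
Let $\mathbf C:\ 0\to C_p\to\dots\to C_0\to0$ be a complex with
$\reg(C_i)\leq r+i$ for all $i$ and $\dim H_i(\mathbf C)\leq1$ for all $i>0$.
Then $\reg H_0(\mathbf C)\leq r$.
\end{lemma}

The next lemma is a weak form of Green's hyperplane restriction theorem
\cite{Gr}, which was extended to modules in \cite{Gre}. We include a proof,
following Green's induction.

\begin{lemma}\label{green}
Let $U$ be a module over a polynomial ring in $m\geq1$ variables, generated in
degrees at most $g$, and let $j\geq g$. For a general linear form $l$,
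\[
(j-g+1)\dim(U/lU)_j\leq m\dim U_j.
\]
\end{lemma}
\begin{proof}
Put $k=j-g$ and $c=\dim U_j$. Let $c'$ be the minimum of $\dim(U/lU)_j$ over
all linear forms $l$; it is attained for general $l$. Since $c'\leq c$, it
suffices to prove that $(k+m-1)c'\leq(m-1)c$. This is clear if $k=0$, and also
if $m=1$ and $k>0$, because then $c'=0$.

In the remaining cases we use induction on $k+m$. Fix $l'\neq0$ attaining the
minimum. The module $V=l'U$ is generated in degrees at most $g+1$, and
$\dim V_j=c-c'$. The quotient $U'=U/V$ is a module over a polynomial ring in
$m-1$ variables, and $\dim U'_j=c'$. For general $l$ we have
$c'\leq\dim(V/lV)_j+\dim(U'/lU')_j$, so by induction
\[
(k+m-2)c'\leq(m-1)(c-c')+(m-2)c'=(m-1)c-c'.\qedhere
\]
\end{proof}

\section{Regularity of tensor products}
The following lemma reduces the number of variables from $n$ to $\delta$.
Passing to a linearly presented truncation is also the starting point of
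\cite{CD}.

\begin{lemma}\label{reduction}
Let $\mathbf C:\ 0\to C_p\to\dots\to C_0\to0$ be a complex of free
$R$-modules, with $C_i$ generated in degrees at most $r+i$. Suppose that
$\dim H_i(\mathbf C)\leq\delta$ for all $i>0$, where $1\leq\delta\leq n$. Put
$T=H_0(\mathbf C)$ and assume that $T_r\neq0$. Then there is a linearly
presented module $P$ with $\dim T_r$ generators, over a polynomial ring in
$\delta$ variables, such that $\reg(T)\leq r+\reg(P)$.
\end{lemma}
\begin{proof}
Choose general linear forms $l_1,\dots,l_\delta$, and put
\[
A=K[l_1,\dots,l_\delta],\qquad \bar R=R/(l_1,\dots,l_\delta),\qquad
\bar{\mathbf C}=\mathbf C\otimes\bar R.
\]
The forms are a filter regular sequence on $T$, and
$H_q(\mathbf C)\otimes\bar R$ has finite length for $q>0$. So in the spectral
sequence
$\tor_i^R(H_q(\mathbf C),\bar R)\Rightarrow H_{i+q}(\bar{\mathbf C})$ all the
terms with $i+q>0$ have finite length, and the same holds for
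$H_i(\bar{\mathbf C})$ with $i>0$. Applying Lemma \ref{complex} to
$\bar{\mathbf C}$ and to $\dots\to\bar C_2\to\bar C_1\to0$, we get
\[
\reg(T\otimes\bar R)\leq r,\qquad \reg\coker(\bar C_2\to\bar C_1)\leq r+1.
\]
As $H_1(\bar{\mathbf C})$ is a submodule of finite length of this cokernel, it
vanishes in degrees greater than $r+1$. So does its quotient
$\tor_1^R(T,\bar R)$.

We now regard $T$ as an $A$-module. It need not be finitely generated, but it
is bounded below and has finite-dimensional components, so minimal free
presentations exist. The Koszul complex on $l_1,\dots,l_\delta$ shows that
$\tor_q^A(T,K)=\tor_q^R(T,\bar R)$. Let $T'=T_{\geq r}$. The module
$\tor_q^A(T/T',K)$ lives in degrees less than $r+q$. Hence, by the long exact
sequence, $\tor_1^A(T',K)$ vanishes in degrees greater than $r+1$. The minimal
relations of $T'$ over $A$ are therefore linear relations among the generators
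of degree $r$. Thus
\[
T'\cong P(-r)\oplus(\text{a free $A$-module}),
\]
where $P$ is linearly presented over $A$ with $\dim T_r$ generators. In
particular $\reg(P)\geq0$.

The long exact sequence now shows that, for $q>0$, the module
$\tor_q^R(T,\bar R)$ lives in degrees at most $r+q+\reg(P)$. So
$\reg\tor_q^R(T,\bar R)\leq r+q+\reg(P)$ for all $q\geq0$. The spectral
sequence
$\tor_i^{\bar R}(\tor_q^R(T,\bar R),K)\Rightarrow\tor_{i+q}^R(T,K)$ gives the
conclusion.
\end{proof}

The regularity of $P$ is bounded in Theorem \ref{module}, whose proof does not
depend on the present section. Together the two statements give our main
result.

\begin{theorem}\label{tensor}
Let $M$ and $N$ be finitely generated graded $R$-modules with
$\dim\tor_1^R(M,N)\leq\delta$, where $\delta\geq1$. Let
$r\geq\reg(M)+\reg(N)$ and $\mu\geq\max\{1,\dim_K(M\otimes N)_r\}$ be
integers. Then
\[
\reg(M\otimes N)\leq r+(12\mu)^{F_{\delta-1}}-1.
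\]
\end{theorem}
\begin{proof}
We may assume that $\delta\leq n$. Let $\mathbf C$ be the tensor product of
the minimal free resolutions of $M$ and $N$. Then $C_i$ is generated in degrees
at most $r+i$, and $H_i(\mathbf C)=\tor_i^R(M,N)$. By the rigidity of $\tor$
\cite[Theorem 2.1]{A}, applied to the localizations of $R$, these modules have
dimension at most $\delta$ for all $i>0$.

Put $T=H_0(\mathbf C)$. If $T_r=0$, then $T_{\geq r}=0$ and $\reg(T)<r$.
Otherwise take $P$ as in Lemma \ref{reduction}. If $\delta=1$, then $P$ has a
linear resolution and $\reg(P)=0=(12\mu)^{F_0}-1$. If $\delta\geq2$, then
$\reg(P)\leq(12\mu)^{F_{\delta-1}}-1$ by Theorem \ref{module} with $d=1$.
\end{proof}

\begin{corollary}\label{IM}
Let $I$ be a nonzero proper homogeneous ideal and let $M\neq0$ be a module with
$\dim\tor_1^R(M,R/I)\leq\delta$, where $\delta\geq1$. If $\mu\geq1$ bounds the
Hilbert function of $M/IM$ in degree $\reg(I)+\reg(M)-1$, then
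\[
\reg(IM)\leq\reg(I)+\reg(M)+(12\mu)^{F_{\delta-1}}-1.
\]
\end{corollary}
\begin{proof}
Apply Theorem \ref{tensor} with $N=R/I$, whose regularity is $\reg(I)-1$, and
use $\reg(IM)\leq\max\{\reg(M),\reg(M/IM)+1\}$.
\end{proof}

\begin{remark}
The higher $\tor$ modules can be bounded in the same way. Keep the notation of
the proof of Theorem \ref{tensor}, let $i\geq1$, and let $\nu\geq1$ bound
$\dim(C_j)_{r+j}$ for $j=i-1$ and $j=i$. The same proof, applied to
truncations of $\mathbf C$, shows that $Q_j=\coker(C_{j+1}\to C_j)$ has
regularity less than $r+j+(12\nu)^{F_{\delta-1}}$ for these $j$. From the exact
sequence
\[
0\to\tor_i^R(M,N)\to Q_i\to C_{i-1}\to Q_{i-1}\to0
\]
we get $\reg\tor_i^R(M,N)\leq r+i+(12\nu)^{F_{\delta-1}}$.
\end{remark}

\section{The regularity of a module in terms of its hyperplane sections}
In this section $P$ is an $R$-module generated by $a\geq1$ elements of degree
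$0$, with relations in degrees at most $d$, where $d\geq1$. We put
\begin{gather*}
R^{(i)}=R/(x_{i+1},\dots,x_n),\qquad P^{(i)}=P\otimes R^{(i)},\\
W^{(i)}=H^0_{R_+}(P^{(i)}),\qquad U^{(i)}=0:_{P^{(i)}}x_i .
\end{gather*}
We choose the coordinates generally, in the order $x_n,x_{n-1},\dots,x_1$.
Then $x_i$ is filter regular on $P^{(i)}$, so that
$U^{(i)}\subseteq W^{(i)}$. We can also arrange that $x_{i-1}$ is general for
the $R^{(i-1)}$-module $U^{(i)}$ in the sense of Lemma \ref{green}, in each of
the finitely many degrees where $U^{(i)}$ is nonzero. Finally we put
\[
\lambda_i=\ell(W^{(i)}),\qquad r_i=\max\{d,\ \reg(P^{(i)})+1\}.
\]
Note that $\lambda_0\leq a$, that $r_1=d$, and that $W^{(i)}$ lives in degrees
$0,\dots,r_i-1$.

The first lemma collects the facts behind the known bounds; compare \cite{CS}
and \cite[Section 3]{CFN}.

\begin{lemma}\label{classical}
\begin{enumerate}
\item For $i\geq1$, the module $W^{(i)}/x_iW^{(i)}$ embeds in $W^{(i-1)}$.
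Hence $\ell(U^{(i)})\leq\lambda_{i-1}$,
$\dim W^{(i)}_t\leq\lambda_{i-1}$ for all $t$, and
$\lambda_i\leq r_i\lambda_{i-1}$.
\item For $i\geq2$, the module $U^{(i)}$ is generated in degrees at most
$r_{i-1}$, and
\[
r_i=\max\{r_{i-1},\ \topd W^{(i)}+1\}\leq r_{i-1}+\lambda_{i-1}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Since $x_i$ is a nonzerodivisor on $P^{(i)}/W^{(i)}$, the map
$W^{(i)}/x_iW^{(i)}\to P^{(i-1)}$ is injective. Together with \eqref{width}
this gives (1).

Let $G_1\to G_0$ be the given presentation of $P$. The module
$U^{(i)}(-1)=\tor_1^{R^{(i)}}(P^{(i)},R^{(i-1)})$ is a quotient of the kernel of
$G_1\otimes R^{(i-1)}\to G_0\otimes R^{(i-1)}$. This kernel is generated in
degrees at most $\max\{d,\reg(P^{(i-1)})+2\}\leq r_{i-1}+1$, which proves the
first claim of (2). The equality follows from \eqref{section}. Finally
$\topd W^{(i)}=\topd U^{(i)}$, and $U^{(i)}$ is nonzero in every degree from
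$r_{i-1}$ up to $\topd U^{(i)}$. Its length is at most $\lambda_{i-1}$, so the
inequality follows.
\end{proof}

Combining the two parts of the lemma bounds $r_i$ essentially by the product
$r_{i-1}\lambda_{i-2}$, and this leads to the exponent $2^n$. We will replace
that product by $r_{i-2}\lambda_{i-3}$. To do so we have to cut $W^{(i)}$ by
forms that are not general. The next lemma holds for \emph{every} value of
$c$, including those for which $l$ is not filter regular on $P^{(i)}$.

\begin{lemma}\label{pencil}
Let $i\geq2$, $c\in K$ and $l=x_{i-1}+cx_i$. Then
\[
\ell(W^{(i)}/lW^{(i)})\leq i\,r_{i-1}\lambda_{i-2}.
\]
\end{lemma}
\begin{proof}
Write $W=W^{(i)}$, $U=U^{(i)}$, $x=x_i$, $y=x_{i-1}$ and $g=r_{i-1}$, and put
$V=W/lW$ and $\bar W=W/xW\subseteq W^{(i-1)}$. We have
$V/xV=\bar W/y\bar W$. So \eqref{width}, \eqref{sub} and Lemma
\ref{classical}(1) give
\[
\dim V_t\leq\ell(\bar W/y\bar W)\leq\ell(W^{(i-1)}/yW^{(i-1)})\leq\lambda_{i-2}
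\]
for all $t$. Thus the degrees $t<g$ contribute at most $g\lambda_{i-2}$ to
$\ell(V)$.

Let $t\geq g$. Then $\bar W_t=0$, that is, $W_t=xW_{t-1}$. Suppose that
$w\in W_t$ represents an element of the kernel of $x:V_t\to V_{t+1}$, say
$xw=lw'$ with $w'\in W_t$. Writing $w'=xw''$, we find $w-lw''\in U_t$. So this
kernel is the image of $U_t$ in $V_t$. Since $yU=lU$ maps to zero in $V$, we
obtain
\[
\dim V_t\leq\dim V_{t+1}+\dim(U/yU)_t\qquad(t\geq g).
\]
Therefore $\dim V_t\leq\sum_{j\geq t}\dim(U/yU)_j$. Now $U$ is a module over
$R^{(i-1)}$ generated in degrees at most $g$, so Lemma \ref{green} gives
\begin{equation}\label{moment}
\sum_{j\geq g}(j-g+1)\dim(U/yU)_j\leq(i-1)\ell(U)\leq(i-1)\lambda_{i-1}.
\end{equation}
The left side bounds $\sum_{t\geq g}\dim V_t$. As
$\lambda_{i-1}\leq g\lambda_{i-2}$, the lemma follows.
\end{proof}

We can now prove the main inequality. The idea is that the top of $W^{(i)}$ is
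dual to the beginning of a module supported on a curve, and that a
hypersurface through this curve meets $x_i=0$ in hyperplanes to which Lemma
\ref{pencil} applies.

\begin{proposition}\label{key}
For $i\geq3$ we have
\[
r_i\leq2r_{i-1}+(2i-1)\,r_{i-2}\lambda_{i-3}.
\]
\end{proposition}
\begin{proof}
Write $W=W^{(i)}$, $U=U^{(i)}$, $x=x_i$, $y=x_{i-1}$, $z=x_{i-2}$, and put
$g=r_{i-1}$ and $L=r_{i-2}\lambda_{i-3}$. By Lemma \ref{classical}(1) we have
$\lambda_{i-1}\leq gL$. We may assume that $W\neq0$, and we put $b=\topd W$.

\emph{Step 1.} Let $f\in K[x,y,z]$ be a form of degree $e$ which is monic of
degree $e$ in $z$. Modulo $x$ it is a product of $e$ linear forms $z+cy$. The
module $\bar W=W/xW$ is contained in $W^{(i-1)}$. So \eqref{width},
\eqref{sub} and Lemma \ref{pencil} for the index $i-1$ give, for all $t$,
\begin{equation}\label{hypersurface}
\dim(W/fW)_t\leq\ell(\bar W/f\bar W)\leq\ell(W^{(i-1)}/fW^{(i-1)})
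\leq e(i-1)L.
\end{equation}

\emph{Step 2.} Let $p\geq0$ be the least integer with $(U/yU)_{g+p}=0$. By
\eqref{moment} we have $\binom{p+1}{2}\leq(i-1)gL$, and so
\[
p\leq\sqrt{2(i-1)gL}.
\]
Since $U$ is generated in degrees at most $g$, both $U/yU$ and $W/xW$ vanish in
all degrees $t\geq g+p$. Put $k=b-g-p$. We will show that
\begin{equation}\label{kbound}
k+1\leq\sqrt{2gL}+(i-1)L,
\end{equation}
and for this we may assume that $k\geq0$.

Let $E$ be the graded $K$-dual of $W$, shifted so that $E_j=(W_{b-j})^*$. Then
$E_0\neq0$ and $E_j=0$ for $j<0$. The kernel of $x$ on $E_j$ is dual to
$(W/xW)_{b-j}$. Moreover $(E/xE)_j$ is dual to $U_{b-j}$, so the kernel of $y$
on $(E/xE)_j$ is dual to $(U/yU)_{b-j}$. Both kernels vanish for $j\leq k$.
Hence the Koszul homology $H_1(x,y;E)=\tor_1^{K[x,y]}(E,K)$ vanishes in degrees
at most $k$. In other words, the minimal generators of $E$ over $K[x,y]$
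satisfy no relation in these degrees.

\emph{Step 3.} Let $q\geq0$ be the least integer such that $E$ has no minimal
generator over $K[x,y]$ in degree $q+1$, and let $q'=\min\{q,k\}$. There is a
generator in each of the degrees $0,\dots,q'$. By Step 2 and Lemma
\ref{classical}(1),
\[
\binom{q'+2}{2}\leq\dim E_{q'}\leq\lambda_{i-1}\leq gL.
\]
Thus $q'+1\leq\sqrt{2gL}$, which proves \eqref{kbound} if $k\leq q$.

Suppose that $k>q$. Let $\xi_1,\dots,\xi_e$ be the minimal generators of degree
at most $q$, and let $E'$ be the $K[x,y]$-module that they span. By the choice
of $q$, it contains $E_j$ for all $j\leq q+1$. Hence
$z\xi_\alpha=\sum_\beta\theta_{\alpha\beta}\xi_\beta$, where
$\theta_{\alpha\beta}\in K[x,y]$ is zero or homogeneous of degree
$1+\deg\xi_\alpha-\deg\xi_\beta$. The determinant
$f=\det(z\,\mathrm{Id}-\theta)$ is a form of degree $e$, monic in $z$, and it
annihilates $E'$. By Step 2 and \eqref{hypersurface},
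\[
e(k-q+1)\leq\dim E'_k\leq\dim(0:_Ef)_k=\dim(W/fW)_{b-k}\leq e(i-1)L.
\]
Dividing by $e$ gives $k+1\leq q+(i-1)L$. As $q=q'$, this proves
\eqref{kbound}.

Finally, using $\sqrt{2uv}\leq u/2+v$ twice, we get
\[
b+1=g+p+k+1\leq g+\sqrt{2(i-1)gL}+\sqrt{2gL}+(i-1)L\leq2g+(2i-1)L.
\]
Since $r_i=\max\{g,b+1\}$, the proof is complete.
\end{proof}

\begin{theorem}\label{module}
Let $n\geq2$, and let $P$ be an $R$-module generated by $a\geq1$ elements of
degree $0$, with relations in degrees at most $d$, where $d\geq1$. Then
\[
\reg(P)\leq(12ad)^{F_{n-1}}-1.
\]
In particular $\reg(I)\leq(12d)^{F_{n-1}}$ for every homogeneous ideal $I$
generated in degrees at most $d$.
\end{theorem}
\begin{proof}
Put $L_i=a\,r_1\cdots r_i$ and $D=12ad$. By Lemma \ref{classical} we have
$\lambda_i\leq L_i$, and $r_i\leq2L_{i-1}$ for $i\geq2$. In particular
$r_2\leq2ad$, which settles the case $n=2$. For $i\geq3$, Proposition
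\ref{key} gives
\[
r_i\leq(2i+3)L_{i-2},\qquad\text{and so}\qquad L_i\leq(2i+3)L_{i-1}L_{i-2}.
\]
We claim that $3(i+3)L_i\leq D^{F_{i+1}}$ for all $i\geq1$. This holds for
$i=1,2$, because $L_1=ad$ and $L_2\leq2(ad)^2$. It follows by induction for
$i\geq3$, because then $3(i+3)(2i+3)\leq3(i+2)\cdot3(i+1)$. So for $n\geq3$ we
obtain $\reg(P)+1\leq r_n\leq3(n+1)L_{n-2}\leq D^{F_{n-1}}$. For the last
statement take $P=R/I$.
\end{proof}

\begin{corollary}\label{dimtwo}
Let $n\geq3$, and let $I$ be a homogeneous ideal generated in degrees at most
$d$ with $\dim R/I=2$. Then $\reg(I)\leq2n^2d^{\,n-2}$.
\end{corollary}
\begin{proof}
Take $P=R/I$. The ring $P^{(n-3)}$ is Artinian, so it is a quotient of a
complete intersection of $n-3$ forms of degree $d$, and
$\lambda_{n-3}\leq d^{n-3}$. An ideal generated in degrees at most $d$ in $m$
variables, whose quotient has dimension at most one, has regularity at most
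$m(d-1)+1$ by \cite[Corollary 1.3(i)]{CF}. Hence
$r_{n-2}\leq r_{n-1}\leq(n-1)d$. Proposition \ref{key} now gives
$r_n\leq(n-1)(2n+1)d^{n-2}$.
\end{proof}

\begin{remark}
For $n\geq4$ and $h\geq2$, Chardin and Fall \cite[Proposition 3.2]{CF}
construct an ideal $I\subset R$ with $\dim R/I=2$, generated in degrees at most
$(n-2)h+2^{n-4}-1$, with $\reg(I)\geq h^{n-2}$. So the power of $d$ in
Corollary \ref{dimtwo} is optimal, and so is the one in Theorem \ref{module}
for $n=4$ and $n=5$.
\end{remark}

\section{Lower bounds}
In this section $K$ is any field. As in \cite{MM} and \cite{Y}, we construct
large exponents recursively, and as in \cite{BS} we turn them into syzygies of
high degree. Working with modules allows us to attach several copies of one
construction without adding variables. We can then raise an exponent to the
power $m$ at the cost of $m$ variables, and the best choice is $m=3$.

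\begin{definition}
A positive integer $h$ is \emph{$(k,s)$-realizable} if there is a module
$\Gamma$ over $K[z,X_1,\dots,X_k]$, not necessarily graded, with the following
properties. It has a finite presentation with at most $s$ generators and with
entries of degree at most one, and two of these generators, $e$ and $e'$,
satisfy
\[
\ann(e)=(X_1,\dots,X_k),\qquad e'=z^he.
\]
\end{definition}

For instance $h$ is $(0,h+1)$-realizable: take generators $e_0,\dots,e_h$ and
relations $e_{j+1}=ze_j$. The binomials in the next proof are a variant of the
familiar ones that show the sharpness of the effective Nullstellensatz.

\begin{lemma}\label{step}
If $h$ is $(k,s)$-realizable and $m\geq2$, then $h^m$ is
$(k+m,\,2ms+1)$-realizable.
\end{lemma}
\begin{proof}
Let $B=K[z,y_1,\dots,y_m]$, and let $J\subset B$ be the ideal generated by
\[
y_2-z^hy_1,\qquad y_{i+1}y_1^h-y_1y_i^h\ \ (2\leq i<m),\qquad
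y_jy_1^{(m-1)h}\ \ (1\leq j\leq m).
\]
We claim that $y_1^{(i-2)h}(y_i-z^{h^{i-1}}y_1)\in J$ for $2\leq i\leq m$. This
is clear for $i=2$. If it holds for $i$, then
$y_1^{(i-2)h}(y_i^h-z^{h^i}y_1^h)\in J$. For $i<m$, multiplying by $y_1$ and
using the second family of generators gives the claim for $i+1$. For $i=m$ we
get
\begin{equation}\label{power}
y_1^{(m-2)h}y_m^h\equiv z^{h^m}y_1^{(m-1)h}\pmod J.
\end{equation}
The map $B\to K[z,y_1]/(y_1^{(m-1)h+1})$ which fixes $z$ and $y_1$, and sends
$y_i$ to $z^{h^{i-1}}y_1$ for $i\geq2$, vanishes on $J$. Therefore
\begin{equation}\label{colon}
J:y_1^{(m-1)h}=(y_1,\dots,y_m).
\end{equation}

We now embed $B/J$ in a module over $B[X]=B[X_1,\dots,X_k]$ whose presentation
has entries of degree at most one. Let $\Gamma$ realize $h$. For each variable
$u$ of $B$, renaming $z$ as $u$ and extending scalars to $B[X]$ gives a module
$\Gamma_u$ in which $\ann(e)=(X)$ and $e'=u^he$.

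Start with the module $G=B[X]/(X)=Bv$. Suppose that $G$ has been enlarged, and
that $w\in Bv$ is one of the generators in its presentation. We may replace $G$
by
\[
(G\oplus\Gamma_u)/B[X](w-e).
\]
The old module $G$ embeds in the new one, because $\ann(e)=(X)$ annihilates
$w$. This operation adds at most $s$ generators, one of which equals $u^hw$.
After at most $2m$ such operations, the generators of $G$ include
\[
v,\quad z^hv,\quad y_i^hv\ \ (1\leq i\leq m),\quad
y_1^{jh}v\ \ (2\leq j\leq m-1),\quad y_1^{(m-2)h}y_m^hv.
\]
For each of the listed generators $f$ of $J$, the element $fv$ is a linear
combination of these with coefficients of degree at most one. So $G/Jv$ has a
presentation of the required kind with at most $2ms+1$ generators, and it
contains $Bv/Jv\cong B/J$. By \eqref{power} and \eqref{colon}, the generators
$y_1^{(m-1)h}v$ and $y_1^{(m-2)h}y_m^hv$ realize $h^m$, with the $k+m$
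auxiliary variables $X_1,\dots,X_k,y_1,\dots,y_m$.
\end{proof}

\begin{proposition}\label{lowermodule}
Let $n\geq2$ and $h\geq2$. Over a polynomial ring in $n$ variables there is a
linearly presented module $P$ with at most $2^{n-1}h$ generators and
$\reg(P)\geq h^{\gamma_{n-2}}-2$.
\end{proposition}
\begin{proof}
Put $k=n-2$ and $H=h^{\gamma_k}$. If $k\geq2$, then $\gamma_k$ is a product of
integers $m\geq2$ with sum $k$. Each application of Lemma \ref{step} multiplies
$s+1$ by at most $2m\leq2^m$. So $H$ is $(k,s)$-realizable with
$s\leq2^k(h+2)\leq2^{n-1}h$. This also holds for $k=0$, and for $k=1$ by
letting $X_1$ act as zero. Let $\Gamma,e,e'$ realize $H$.

Replace the constant term $c$ of each entry of the presentation of $\Gamma$ by
$ct$, where $t$ is a new variable. This gives a linearly presented module
$\tilde\Gamma$ over $A=K[z,t,X_1,\dots,X_k]$ with
$\tilde\Gamma/(t-1)\tilde\Gamma=\Gamma$. The module
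$P=\tilde\Gamma/(Ae+Ae')$ is linearly presented as well. It is also the
cokernel of the map $A(-1)^b\oplus A^2\to A^s$ given by the relations of
$\tilde\Gamma$ together with $e$ and $e'$. The kernel of this map is generated
in degrees at most $\max\{1,\reg(P)+2\}$. So is its projection to $A^2$, which
is
\[
Y=\{(p,q)\in A^2:\ pe+qe'=0\text{ in }\tilde\Gamma\}.
\]
Since $e'=z^He$ in $\Gamma$, we have $t^j(z^H,-t^H)\in Y$ for some $j$. Hence
every homogeneous generating set of $Y$ contains a pair $(p,q)$ such that $q$
remains nonzero after setting $t=1$ and $X=0$. As $\ann(e)=(X)$ in $\Gamma$,
this substitution gives $p=-z^Hq\neq0$. So $\deg p\geq H\geq2$, and
$\reg(P)+2\geq H$.
\end{proof}

\begin{theorem}\label{lowertensor}
Let $\delta\geq2$ and $h\geq2$. Over a polynomial ring $R$ in $\delta+1$
variables there are modules $M$ and $N$ with $\reg(M)=\reg(N)=0$ and
$\dim\tor_1^R(M,N)\leq\delta$ such that
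\[
\dim_K(M\otimes N)_0\leq(\delta+1)2^{\delta-1}h
\qquad\text{and}\qquad
\reg(M\otimes N)\geq h^{\gamma_{\delta-2}}-2.
\]
\end{theorem}
\begin{proof}
Let $P=\coker(\varphi:A(-1)^b\to A^a)$ be given by Proposition
\ref{lowermodule} in $\delta$ variables. Discarding redundant relations, we may
assume that $b\leq\delta a$. Put $R=A[y]$ and $N=R/(y)$, and let $M$ be the
cokernel of
\[
(\varphi,\ y\,\mathrm{Id}):R(-1)^b\longrightarrow R^a\oplus R^b.
\]
This map is injective, so $\reg(M)=0$. The module $\tor_1^R(M,N)$ is
annihilated by $y$, so its dimension is at most $\delta$. Finally
$M\otimes N=P\oplus A^b$, and this module has $a+b\leq(\delta+1)a$ generators.
\end{proof}

In particular, for $\delta\geq2$ no bound on $\reg(M\otimes N)$ can depend only
on $\reg(M)$, $\reg(N)$, $\delta$ and $n$. Since
$\gamma_{\delta-2}=F_{\delta-1}$ for $2\leq\delta\leq5$, we obtain the
following.

\begin{corollary}
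The exponent $F_{\delta-1}$ in Theorem \ref{tensor} is optimal for
$\delta\leq5$.
\end{corollary}

The construction also applies to ideals.

\begin{corollary}
Let $n\geq4$, $h\geq2$ and $d=2^{n-3}h$. There is an ideal $I$ in $n$
variables, generated by forms of degree $d$, with
$\reg(I)\geq h^{\gamma_{n-4}}$.
\end{corollary}
\begin{proof}
Take $P$ from Proposition \ref{lowermodule} over a ring $A$ in $n-2$ variables.
After adding a free summand we may assume that $P$ has exactly $d$ generators.
Identify them with the monomials of degree $d-1$ in two new variables $u,v$,
and let $I\subset R=A[u,v]$ be generated by $(u,v)^d$ and the relations of $P$.
Then $R/I$ is a finite $A$-module with $P(1-d)$ as a direct summand. Its local
cohomology can be computed over $A$, so
$\reg(I)=\reg(R/I)+1\geq\reg(P)+d$.
\end{proof}

\begin{remark}
The constructions in Lemma \ref{reduction} and Theorem \ref{lowertensor} show
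that the best exponent in Theorem \ref{tensor} is the best exponent of $a$ in a
regularity bound for linearly presented modules with $a$ generators in $\delta$
variables. We have shown that it lies between $\gamma_{\delta-2}$ and
$F_{\delta-1}$. The first case left open is $\delta=6$, where it lies between
$4$ and $5$.
\end{remark}

\end{document}
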